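\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Hm}{\mathcal{H}^m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\title{\textbf{Mean convex ancient flows that sweep out a convex region}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_t=\partial K_t\subset\R^{m+1}$ be a smooth, properly embedded
ancient mean curvature flow with $H>0$, and let $U$ be the union of the
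domains $K_t$. We use $H$ as a positive solution of the Jacobi equation
to decide when the flow is convex. There are two results. The first
holds in every dimension: if $U$ is convex and is not the whole space,
then $U$ is a slab and every $K_t$ is convex. The second says that, for
$m\le 6$, the flow is convex if and only if $U$ is convex. We assume no
curvature bound, pinching, entropy bound, noncollapsing or
self-similarity.
\end{abstract}

\section{Introduction}

Throughout the paper $m\ge2$, and $\{K_t\}_{t<T}$, $T\le+\infty$, is a
family of closed domains of $\R^{m+1}$ with nonempty smooth boundaries
$M_t$, compact or not. The family is required to be proper, in the sense
that $\cK=\{(x,t):x\in K_t\}$ is closed in $\R^{m+1}\times(-\infty,T)$
and has smooth boundary $\cM=\{(x,t):x\in M_t\}$. Let $\nu$ be the outer
unit normal of $K_t$, let $A=\di\nu$ be the shape operator, with
eigenvalues $k_1\le\dots\le k_m$, and put $H=k_1+\dots+k_m$. We call the
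family a \emph{mean convex ancient flow} if $H>0$ and $M_t$ moves with
velocity $-H\nu$. In this case $K_t\subset\inte K_s$ for $s<t$, and the
flow \emph{sweeps out} the open set
$$
U=\bigcup_{t<T}K_t .
$$
If every $K_t$ is convex, then so is $U$. We are concerned with the
converse. A \emph{slab} is the open region between two parallel
hyperplanes.

\begin{theorem}\label{main}
Let $M_t=\partial K_t$ be a mean convex ancient flow in $\R^{m+1}$,
$m\ge2$, with $U$ convex. Suppose that all the $M_t$ lie in a fixed
half-space, as happens whenever $U\ne\R^{m+1}$. Then $U$ is a slab and
every $K_t$ is convex.
\end{theorem}

\begin{remark}
X.-J. Wang \cite{wang} proved that a \emph{convex} ancient flow sweeps
out a slab or the whole space. Flows in slabs exist in every dimension
\cite{wang,blt}. In Theorem \ref{main} convexity is part of the
conclusion.
\end{remark}

\begin{remark}\label{transl}
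Let $\Omega\subsetneq\R^m$ be a convex domain and let $u$ solve
$$
\dive\Big(\frac{Du}{\sqrt{1+|Du|^2}}\Big)=\frac1{\sqrt{1+|Du|^2}}
\quad\text{in }\Omega,\qquad |u|\to\infty\quad\text{at }\partial\Omega .
$$
Theorem \ref{main} implies that $\Omega$ is a slab and $u$ is convex; see
the end of Section \ref{sec3}. Convexity was proved by Spruck and Xiao
\cite{sx} for $m=2$. Here there is no restriction on $m$.
\end{remark}

The question of which mean convex ancient flows are convex comes from
singularity analysis. Blow-ups of closed mean convex flows are convex, by
Huisken and Sinestrari \cite{hs} and White \cite{w00,w03}. So are
noncollapsed ancient flows, by Haslhofer and Kleiner \cite{hk}, and
ancient flows with a cylindrical blow-down, by Bamler and Lai \cite{bl}.
None of these results applies to a flow in a slab, whose blow-down is a
hyperplane of multiplicity two. For translators, besides \cite{sx}, there
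is the theorem of Spruck and Sun \cite{ss} on the uniformly $2$-convex
case. On the other hand, Mramor and Payne \cite{mp} constructed, for
every $m\ge2$, a nonconvex mean convex eternal flow that comes out of the
catenoid. For $m\ge3$ it even lies in a slab. The region that it sweeps
out is one side of the catenoid, so the hypothesis on $U$ cannot be
dropped. Our second result shows that in low dimensions the shape of $U$
is the only obstruction.

\begin{theorem}\label{main2}
Let $M_t=\partial K_t$ be a mean convex ancient flow in $\R^{m+1}$,
$2\le m\le6$. Then every $K_t$ is convex if and only if $U$ is convex. In
particular, the flow is convex if $M_t$ leaves every compact set as
$t\to-\infty$.
\end{theorem}

\begin{remark}
As far as we know, this is new even for closed surfaces in $\R^3$. A
convex ancient flow with $U=\R^{m+1}$ is noncollapsed \cite{bn,bll}.
Hence, by \cite{bc,ads}, a mean convex ancient flow that sweeps out
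$\R^3$ is a round sphere, a round cylinder, a bowl or an ancient oval.
For $3\le m\le6$ the classification of \cite{bl} applies in the same way.
\end{remark}

\begin{remark}
Theorem \ref{main2} fails for $m\ge8$, because of the nonconvex entire
translating graphs of D\'avila, del Pino and Wei \cite{ddw}. Thus the
only case that we leave undecided is $m=7$, $U=\R^8$.
\end{remark}

Our starting point is an idea used by Impera, Mari and Rigoli \cite{imr}:
a Gauss map component or a support function that never vanishes is a
positive solution of a Jacobi equation, and the resulting spectral bound
restricts the global geometry. Here the positive solution is $H$. On a
blow-down it becomes the support function, and the spectral bound gives
regularity (Proposition \ref{shrink}). The same mechanism isolates the
hyperplanes of multiplicity two (Lemma \ref{isol}). On the flow itself,
$H$ minus a constant is a strict supersolution, and this reduces
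convexity to the region where $H$ is small (Proposition \ref{pinch}).
One-sided minimization, and the passage from expanding holes to a
Bernstein theorem and then to sheeting, are due to White \cite{w00}. He
treats blow-ups of compact flows, so we prove the versions that we need.

\section{Preliminaries}

Write $\Box=\partial_t-\Delta$, where $\partial_t$ follows the normal
motion. The standard evolution equations are
\begin{equation}\label{evol}
\Box x=0,\qquad \Box\nu=|A|^2\nu,\qquad \Box H=|A|^2H,\qquad
\Box A=|A|^2A .
\end{equation}
We set $q=\max\{-k_1,0\}$, and from now on we assume that $U$ is convex.

It is enough to prove that $q\equiv0$. Indeed, each component of each
$K_t$ is then closed, connected and locally convex, hence convex. A
segment with endpoints in $\inte K_t$ lies in $U$, and so in some $K_s$.
At the largest such $s\le t$ it lies in a convex component of $K_s$ and
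its endpoints are interior. It therefore lies in $\inte K_s$, which
forces $s=t$.

\begin{lemma}\label{om}
If $G$ is open and bounded and $\Hm(\partial G)<\infty$, then
$$
\Hm(M_t\cap G)\le\Hm(\partial G\setminus\inte K_t).
$$
In particular $\Hm(M_t\cap B_r(x))\le C(m)r^m$ for all $x,r,t$.
\end{lemma}

\begin{proof}
The hypersurfaces $M_s$, $s\le t$, foliate $U\setminus\inte K_t$. Their
normals form a smooth unit field with $\dive\nu=H>0$. Choose a convex
open set $W\Subset U$ that contains $K_t\cap\overline G$. The divergence
theorem on $(G\cap W)\setminus K_t$ gives
$$
\Hm(M_t\cap G)\le
\Hm\big((\partial G\cap\overline W)\setminus\inte K_t\big)
+\Hm(G\cap\partial W).
$$
The nearest point projection onto $\overline W$ is $1$-Lipschitz, and the
image of $\partial G\setminus\overline W$ covers $G\cap\partial W$. Since
$\partial G\setminus\overline W$ misses $K_t$, the claim follows.
\end{proof}

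For $X=(x_0,t_0)$ and $r>0$ put
\begin{gather*}
\Phi_X(x,t)=(4\pi(t_0-t))^{-m/2}e^{-|x-x_0|^2/4(t_0-t)},\qquad
\Theta(X,r)=\int_{M_{t_0-r^2}}\Phi_X,\\
P(X,r)=\{(x,t):t\le t_0,\ |x-x_0|^2+t_0-t\le r^2\}.
\end{gather*}
By Huisken's monotonicity formula \cite{hu}, $\Theta(X,r)$ is
nondecreasing in $r$. By the area bound, its limit as $r\to\infty$ is
finite and independent of $X$.

\begin{lemma}\label{mv}
Let $X\in\cM$. Let $g\ge0$ be bounded and locally Lipschitz on
$\cM\cap\{t\le t_0\}$, with $\Box g\le0$ weakly. Then
$g(X)^2\le\int_{M_s}g^2\Phi_X$ for every $s<t_0$.
\end{lemma}

\begin{proof}
We have $\Box g^2\le-2|\nabla g|^2$. For a standard ambient cutoff $\chi$
at scale $R$ this gives $\Box(g^2\chi^2)\le CR^{-2}$. Apply the
monotonicity formula with weight $g^2\chi^2$ and let $R\to\infty$.
\end{proof}

The next estimate needs no upper bound for the curvature. Its denominator
is modelled on Ecker and Huisken \cite{eh}. The Codazzi equations are
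used for a similar purpose by Haslhofer and Hershkovits \cite{hh}.

\begin{proposition}\label{pinch}
Let $X\in\cM$, $r>0$ and $0<2\varepsilon\le H(X)$. Then
$$
\frac qH(X)\le
2\sup_{\cM\cap P(X,r)\cap\{H=2\varepsilon\}}\frac qH
+\frac{C(m)}{\varepsilon^2r^2},
$$
where the supremum over the empty set is zero.
\end{proposition}

\begin{proof}
Take $X=0$ and set $g=H-\varepsilon$, $\eta=1-(|x|^2-t)/r^2$. Let $F$ be
the maximum of $\eta^2q/g$ on the compact set
$\cM\cap P(0,r)\cap\{H\ge2\varepsilon\}$, attained at $Y$. Since
$(q/H)(X)\le F$, we may suppose that $F>0$ and $H(Y)>2\varepsilon$.

The smooth function $p=Fg/\eta^2$ satisfies $k_1\ge-p$ in a backward
neighbourhood of $Y$, with equality at $Y$. Diagonalize $A=(h_{il})$ at
$Y$ and let $n$ be the multiplicity of $k_1$. The variation formulae for
the least eigenvalue \cite[Lemma 5]{bcd} state that, at $Y$,
$$
\nabla_ih_{kl}=-\delta_{kl}\nabla_ip\quad(k,l\le n),\qquad
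-\Delta p\le\Delta h_{11}
-2\sum_i\sum_{l>n}\frac{(\nabla_ih_{1l})^2}{k_l-k_1}.
$$
Moreover $-\partial_tp\ge\Delta h_{11}+|A|^2k_1$ by \eqref{evol}. With
$\Gamma=\sum_i\sum_{l>n}(\nabla_ih_{1l})^2$ we obtain
\begin{equation}\label{boxp}
\Box p\le|A|^2p-\Gamma/|A| .
\end{equation}

We now estimate $\nabla p$ by the Codazzi equations. For $l>n$ we have
$\nabla_lp=-\nabla_1h_{1l}$. If $n\ge2$ and $k\le n$, choose $l\le n$
different from $k$; then
$\nabla_kp=-\nabla_kh_{ll}=-\nabla_lh_{kl}=0$. If $n=1$, then
$$
\sum_{l>1}\nabla_lh_{1l}=\nabla_1(H+p)
=(g+p)\nabla_1\log p+2g\nabla_1\log\eta .
$$
In all cases $|\nabla\log p|\le C\sqrt\Gamma/p+2|\nabla\log\eta|$.

Apply $\Box$ to the identity $\log p+2\log\eta-\log g=\log F$, and use
\eqref{boxp}, $\Box g=|A|^2(g+\varepsilon)$, $|\nabla\eta|\le2/r$ and
$\Box\eta=(2m+1)/r^2$. Since $p\le|A|$ at $Y$, we find
$$
\frac{\varepsilon|A|^2}g+\frac\Gamma{p|A|}
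\le4|\nabla\log p||\nabla\log\eta|+\frac C{r^2\eta^2}
\le\frac\Gamma{p|A|}+\frac{C|A|}{p\,r^2\eta^2}.
$$
Hence $F=\eta^2p/g\le C/(\varepsilon|A|r^2)$. Finally,
$|A|\ge2\varepsilon/\sqrt m$ at $Y$.
\end{proof}

We shall take limits of the flow. A \emph{rescaling} is obtained by moving
a point of $\R^{m+1}\times(-\infty,T)$ to the origin and applying a
rotation and a parabolic dilation. Let $\cK^j,\cM^j$ be rescalings. After
passing to a subsequence, their final times converge to some
$T'\in[0,+\infty]$. By Lemma \ref{om} and Ilmanen's compactness theorem
\cite{il}, their area measures converge for $t<T'$ to an integral Brakke
flow $\mu_t$. The sets $\cM^j$ converge locally to its spacetime support
$\cM'$, where the Gaussian density is at least one. We may also assume
that each point outside $\cM'$ has a neighbourhood which, for all large
$j$, lies inside $\cK^j$, or else lies outside $\cK^j$. Accordingly we
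write
$$
\R^{m+1}=I_t\sqcup M'_t\sqcup O_t,\qquad K'_t=I_t\cup M'_t .
$$
We call these data a \emph{limit flow}, and we identify Brakke flows that
agree for almost every $t$. The following facts will be used freely.
\begin{itemize}
\item[(L1)] The sets $I_t$ and $K'_t$ decrease with $t$. For $G$ as in
Lemma \ref{om},
\begin{equation}\label{omlim}
\mu_t(G)\le\Hm(\partial G\setminus I_t).
\end{equation}
\item[(L2)] In a spacetime neighbourhood of a point of density one, the
convergence is smooth and one-sheeted, by White's regularity theorem
\cite{w05}. There $M'_t$ has $I_t$ on one side and $O_t$ on the other,
and $H\ge0$.
\item[(L3)] By a diagonal argument, limits of rescalings of limit flows
are limit flows. This applies to tangent flows and to blow-downs (tangent
flows at infinity), which are self-similar for $t<0$. If $\Theta(X,r)$ is
independent of $r$, the flow is self-similar about $X$ at earlier times.
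\end{itemize}

For a self-similar limit flow, $\mu_{-1}$ is stationary for the area with
weight $\gamma=e^{-|x|^2/4}$. Constant vector fields give
$\int x\gamma\,\di\mu_{-1}=0$. The same argument shows:
\begin{itemize}
\item[(L4)] A varifold with bounded area ratios which is stationary for
the weight $\gamma$, and lies in a half-space
$\{\langle x,a\rangle\ge0\}$, is supported in the boundary hyperplane.
\end{itemize}

We also need the elementary half of the spectral criterion used in
\cite{imr}, which goes back to \cite{fcs}. If a positive function $v$
solves $\dive(\gamma\nabla v)+V\gamma v=0$ on a manifold, then
\begin{equation}\label{fcs}
\int V\zeta^2\gamma\le\int|\nabla\zeta|^2\gamma
\qquad\text{for all }\zeta\in C^1_c .
\end{equation}
It will be combined with Wickramasekera's regularity and sheeting
theorems \cite[Sections 3 and 18]{wi}. The regular part of a varifold is
the set near which its support is a smooth embedded hypersurface.

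\begin{theorem}[Wickramasekera]\label{wick}
In a smooth Riemannian $(k+1)$-manifold, consider stationary integral
$k$-varifolds that have stable regular part and have no tangent cone
supported on three or more half-hyperplanes with a common boundary. Their
singular sets are empty if $k\le6$, and have Hausdorff dimension at most
$k-7$ otherwise. If a sequence of such varifolds converges to a varifold
with smooth embedded support, the convergence is smooth on compact sets,
possibly with several sheets.
\end{theorem}

This theory was applied to self-shrinkers by Zhu \cite{zhu}. We reduce to
the exactly stable case by adding one variable. Give
$\R^{m+1}\times\R\ni(x,\sigma)$ the conformally flat metric $\bar g$ whose
hypersurface area has weight $\gamma(x)e^{\sigma\sqrt{m+2}}$.

\begin{proposition}\label{shrink}
Let a limit flow be static or self-similar for $t<0$, and let
$\Sigma=M'_{-1}$.
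\begin{itemize}
\item[(i)] At a regular point of $\Sigma$ the multiplicity $\theta$ is
$1$ or $2$, and it equals the number of sides that lie in $O_{-1}$. Where
$\theta=2$ we have $H=0$.
\item[(ii)] Theorem \ref{wick} applies to $\mu_{-1}$ in the static case,
and to $\mu_{-1}\times\R$ with the metric $\bar g$ in the self-similar
case. Thus $\sing\Sigma$ is empty if $m\le6$, and has dimension at most
$m-7$ otherwise.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Apply \eqref{omlim} to thin neighbourhoods of a small disc in
$\Sigma$. This shows that $\theta$ is at most the number of sides in
$O_{-1}$. If $\theta=1$, equality follows from (L2). If $\theta=2$, then
$K'_t=M'_t$ locally. These sets decrease, so the hypersurface does not
move.

(ii) A tangent cone of $\mu_{-1}$ is a static limit flow. Suppose that it
is the product of $\R^{m-1}$ and at least three rays in $\R^2$, with
multiplicities $\theta_i$. By stationarity, the angles between
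consecutive rays are less than $\pi$. By (i), one of these wedges lies in
$O_{-1}$. Take in it the isosceles triangle with legs of length one on
the rays, and with base of length $b<2$. Let $G_0$ be the union of this
open triangle and a thin neighbourhood of the initial unit segments of
all the rays. Use \eqref{omlim} with $G=G_0\times B^{m-1}_L$, divide by
the volume of $B_L^{m-1}$, and let $L\to\infty$ and the thickness tend to
zero. By (i) we get $\sum\theta_i\le\sum\theta_i-2+b$, which is false.

It remains to prove stability. Consider first a component of $\reg\Sigma$
with $H\equiv0$. Let $\zeta\ge0$ be supported in a relatively compact
smooth domain $D$ of this component. Use \eqref{omlim} on the normal
neighbourhood of $D$ of half-width $a+s\zeta$, and let $a\to0$. By (i),
the terms of order zero in $s$ cancel, and those of order two give
$\int|A|^2\zeta^2\le\int|\nabla\zeta|^2$. The sign of $\zeta$ is
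immaterial, and the static case follows. Replacing $\zeta$ by
$\zeta\gamma^{1/2}$ and using $\Delta\gamma^{1/2}\ge-\frac m4\gamma^{1/2}$
gives
\begin{equation}\label{spec}
\int|A|^2\zeta^2\gamma\le
\int\Big(|\nabla\zeta|^2+\frac m4\zeta^2\Big)\gamma .
\end{equation}
In the self-similar case, any other component has $\theta=1$, and on it
$H=\frac12\langle x,\nu\rangle\ge0$ solves
$\dive(\gamma\nabla H)+(|A|^2-\frac12)\gamma H=0$. Hence $H>0$, and
\eqref{spec} follows from \eqref{fcs}. On the line we have
$$
\int(\partial_\sigma\zeta)^2e^{\sigma\sqrt{m+2}}\,\di\sigma\ge
\frac{m+2}4\int\zeta^2e^{\sigma\sqrt{m+2}}\,\di\sigma .
$$
Together with \eqref{spec}, this shows that the second variation
$$
\int_{\reg\Sigma\times\R}
\Big(|\nabla\zeta|^2-\big(|A|^2+\tfrac12\big)\zeta^2\Big)
\gamma e^{\sigma\sqrt{m+2}}
$$
is nonnegative.
\end{proof}

A \emph{double hyperplane} is a static hyperplane $\Pi$ of multiplicity
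two. By (i), it has $K'_t=\Pi$.

\begin{lemma}\label{hole}
Suppose that a limit flow has $K'_t$ contained in a hyperplane $\Pi$ for
$t>a$. Then there is $t_*\in[a,T']$ such that the flow is the double
hyperplane $\Pi$ for $a<t<t_*$, and $K'_t=\emptyset$ for $t>t_*$.
\end{lemma}

\begin{proof}
For almost every $t>a$, the first variation of $\mu_t$ is given by a mean
curvature vector, which is normal to $\Pi$ by Brakke's perpendicularity
theorem \cite{br}. The first variation along fields normal to $\Pi$
vanishes, so $\mu_t$ is stationary. By the constancy theorem it is an
integer multiple $\theta(t)$ of $\Pi$, and $\theta$ is nonincreasing by
Brakke's inequality. We have $\theta\le2$ by \eqref{omlim}. Since $I_t$
is empty, (L2) excludes $\theta=1$ on an interval.
\end{proof}

Finally, we record a known property of the heat equation. We write $G_t$
for the heat kernel of $\R^m$.

\begin{lemma}\label{widder}
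A nonnegative solution $v$ of the heat equation on
$\R^m\times(-\infty,0)$ is convex in space. If also $\partial_tv\le0$,
then $v$ is constant.
\end{lemma}

\begin{proof}
By Widder's theorem, $v(\cdot,t)=G_{t-s}*v(\cdot,s)$ for $s<t$. So, unless
$v\equiv0$, the function $\log v(y,t)+|y|^2/4(t-s)$ is convex in $y$. Let
$s\to-\infty$. If moreover $\Delta v\le0$, then $v(\cdot,t)$ is affine
and nonnegative, and the last claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

By (L4) and Proposition \ref{shrink}, a blow-down of the flow is a
hyperplane of multiplicity one or two. Multiplicity one would give
$\Theta\equiv1$ at all points of $\cM$, so that the flow is flat, contrary
to $H>0$. In the rest of this section we use only that $U$ is convex and
that
\begin{equation}\label{hyp}
\text{some blow-down of the flow is a double hyperplane for }t<0 .
\end{equation}
It follows that $\Theta\le2$ for the flow and for all its limit flows. By
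(L3), if a limit flow has density two at a point, then at earlier times
it coincides with its tangent flow at that point.

Fix a rotation invariant metric for the weak convergence of Radon
measures on $\R^{m+1}\times(-\infty,0)$. Given a smooth or limit flow,
rescale it by $1/r$ about $X$. Let $\delta(X,r)$ be the distance from the
resulting measure $\di\mu_t\,\di t$ to the set of double hyperplanes
through the origin. This number is continuous in $r$ and under
convergence of flows.

\begin{lemma}\label{isol}
There is $\delta_0>0$ such that every self-similar limit flow with
$\delta(0,1)\le\delta_0$ is a double hyperplane for $t<0$. Moreover, for
each $\varepsilon>0$ there is $\varepsilon'>0$ such that, for $X\in\cM$,
the inequality $\delta(X,r)\le\varepsilon'$ implies
$\delta(X,s)\le\varepsilon$ for all $s\ge r$.
\end{lemma}

\begin{proof}
Let self-similar limit flows converge to a double hyperplane. By
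Proposition \ref{shrink} and Theorem \ref{wick}, their slices at $t=-1$
converge smoothly, with two sheets that are either disjoint or equal. If
the sheets are disjoint along a subsequence, their normalized difference
converges, by Harnack's inequality, to a positive solution of
$\dive(\gamma\nabla v)+\frac12\gamma v=0$ on $\R^m$. This contradicts
\eqref{fcs} as $\zeta\to1$. So the sheets are eventually equal. The flow
then has a point whose tangent flow is a double hyperplane, and it is
itself a double hyperplane.

Suppose that the second claim fails for some $\varepsilon\le\delta_0$.
Then there are $X_j$ and $r_j<s_j$ with $\delta(X_j,r_j)\to0$ and
$\delta(X_j,s_j)=\varepsilon$. Necessarily $\Theta(X_j,r_j)\to2$ and
$s_j/r_j\to\infty$. The limit at scale $s_j$ has
$\Theta(0,\cdot)\equiv2$, so it is self-similar. It also has
$\delta(0,1)=\varepsilon$, against the first claim.
\end{proof}

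\begin{lemma}\label{split}
If $\cM'\cap\{t<t_0\}$ is disconnected for some $t_0\le T'$, then the
limit flow consists, for all $t<T'$, of two distinct parallel static
hyperplanes of multiplicity one.
\end{lemma}

\begin{proof}
For $t<t_0$ the flow is the sum of two nonzero Brakke flows with disjoint
supports. For each of them the limit of $\Theta$ as $r\to\infty$ is at
least one, and the sum of these limits is at most two. So each has
$\Theta\equiv1$ at every point of its support, and is a static hyperplane
up to the time of that point. By (L2), neither can disappear before
$t_0$. If $t_0<T'$, comparison with shrinking spheres keeps the support
in disjoint neighbourhoods of the two hyperplanes for a little longer.
The largest admissible $t_0$ is therefore $T'$.
\end{proof}

\begin{lemma}\label{bern}
Let a limit flow have $T'=+\infty$, and suppose that
\begin{equation}\label{two}
\delta(0,s)\le\delta_0,\qquad\dist(0,K'_{s^2})\le s
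\qquad\text{for all }s>1 .
\end{equation}
Then it is a double hyperplane or a pair of parallel static hyperplanes.
\end{lemma}

\begin{proof}
By Lemma \ref{isol} every blow-down is a double hyperplane for $t<0$. So
every limit of $R^{-1}K'_{-R^2}$ as $R\to\infty$ lies in a hyperplane. In
particular, no $K'_t$ contains a half-space.

\emph{Step 1: the set $K'_\infty=\bigcap_tK'_t$ is nonempty.} Otherwise
$\tau(R)=\sup\{t:\dist(0,K'_t)\le R\}$ is finite, and $\tau(R)\ge R^2$
for $R>1$. Summing over dyadic radii shows that
$\tau(2R)-\tau(R)\ge R^2$ along a sequence $R\to\infty$. Rescale by $1/R$
about $(0,\tau(R))$. For $0<t<1$ the limit sets lie in a hyperplane
through the origin, miss $B_1$ and meet $\overline B_2$. This contradicts
Lemma \ref{hole}.

\emph{Step 2: $K'_\infty$ contains a hyperplane.} On any smooth
rescaling, and for $0\le\psi\in C^1_c(\R^{m+1})$,
$$
\frac{\di}{\di t}\int_{M_t}\psi\le\int_{M_t}H|D\psi|,\qquad
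\int\di t\int_{M_t}H|D\psi|\le\int_{\R^{m+1}}|D\psi| .
$$
With the area bound, this bounds the total variation of
$t\mapsto\int\psi\,\di\mu_t$ in terms of $\psi$ alone. Hence $\mu_t$ has
a limit $\mu_\infty$ as $t\to+\infty$, which defines a static limit flow
supported in $K'_\infty$. It is nonzero, because for $t\ge0$ the set
$M'_t$ meets a fixed segment from $K'_\infty$ to $O_0$. The blow-downs of
$\mu_\infty$ lie in hyperplanes, and by Theorem \ref{wick} the
convergence to them is smooth. Scaling back, the support of $\mu_\infty$
is smooth and totally geodesic. So it contains a hyperplane
$\Pi=\{z=0\}$, where $z$ is an affine coordinate.

\emph{Step 3: conclusion.} Let $(x,t)\in\cM'$ with $x\in\Pi$, and let
$\Sigma$ be the slice at time $-1$ of a tangent flow there. The outer
region of this tangent flow misses $\Pi$. By Proposition
\ref{shrink}(i), $\reg\Sigma$ lies locally on one side of $\Pi$, so
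$\Pi\cap\reg\Sigma$ is open in $\reg\Sigma$ by the strong maximum
principle. Since $\mathcal H^{m-1}(\sing\Sigma)=0$, the parts of the
varifold in $\{z>0\}$ and in $\{z<0\}$ are separately stationary for the
weight $\gamma$. They vanish by (L4). Thus $\Sigma=\Pi$.

If the multiplicity is two at some such point, the flow is the double
hyperplane $\Pi$ at earlier times, and at all times by Lemma \ref{hole}.
Otherwise, near each such $(x,t)$ the flow is a smooth graph on one side
of $\Pi$. Moreover $x\in M'_s$ for all $s>t$, because $x\in K'_\infty$
and $I_s\subset I_t$. By the strong maximum principle the flow coincides
with $\Pi$ near $(x,t)$. Hence the parts of $\cM'$ where $z>0$, $z=0$ and
$z<0$ are all open in $\cM'$. At least two of them are nonempty, since
otherwise $I_t$ would contain a half-space. Now apply Lemma \ref{split}.
\end{proof}

\begin{proposition}\label{sheet}
Suppose that rescalings $\cK^j$ converge, for $t<0$, to a double
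hyperplane $\Pi$. Then, on each compact subset of $\{t<0\}$ and for large
$j$, $\cK^j$ is the region between two graphs $\phi^j_-<\phi^j_+$ over
$\Pi$, and $\phi^j_\pm\to0$ smoothly.
\end{proposition}

\begin{proof}
It suffices to bound $|A|$ locally. The interior estimates of \cite{eh}
then give smooth convergence of the sheets, and the mass shows that there
are two. If there is no such bound, the usual point selection gives
$X_j=(x_j,t_j)\in\cM^j$, in a compact subset of $\{t<0\}$, such that
$\rho_j=|A|(X_j)^{-1}\to0$ and $|A|\le2/\rho_j$ on $P(X_j,\rho_j)$.

Fix $r_0>0$ with $\sup_jt_j+r_0^2<0$. Let $r_j$ be the infimum of those
$r>0$ for which
\begin{equation}\label{twoj}
\delta(X_j,s)\le\delta_0,\qquad\dist(x_j,K^j_{t_j+s^2})\le s
\qquad\text{for all }s\in[r,r_0].
\end{equation}
The hypothesis gives $r_j\to0$. Also $r_j>0$, because the tangent flow at
$X_j$ has multiplicity one. The limit about $X_j$ at scale $r_j$
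satisfies \eqref{two}, so it is static by Lemma \ref{bern}. Hence the
second inequality in \eqref{twoj} also holds for $s\in[r_j/2,r_j]$ and
large $j$. By minimality, $\delta(X_j,r_j)=\delta_0$. The limit therefore
consists of two distinct hyperplanes, and (L2) gives $r_j/\rho_j\to0$.

Consequently the limit about $X_j$ at scale $\rho_j$ satisfies
\eqref{two} as well, and it is supported on parallel hyperplanes. But at
this scale the sheet through $X_j$ converges smoothly in a backward
neighbourhood of the origin, where $|A|=1$. This is a contradiction.
\end{proof}

We can now find the slab. The next statement plays the role of Wang's
width estimate for convex flows \cite{wang}. We write
$x=(y,z)\in\R^m\times\R$.

\begin{proposition}\label{slab}
There are $\delta_1,\tau_0,C>0$ with the following property. Let
$X\in\cM$ and $\delta(X,r)\le\delta_1$, and rescale so that $X=0$ and
$r=1$. After a rotation, for $t\le-\tau_0$ the part of $K_t$ over
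$\{|y|\le\frac14|t|^{2/3}\}$ is $\{\phi_-(y,t)\le z\le\phi_+(y,t)\}$,
where
$$
|\phi_\pm-\ell_\pm|+|D\phi_\pm|+|D^2\phi_\pm|\le C|t|^{-2/5}
$$
for some constants $\ell_\pm$. In particular $U=\{\ell_-<z<\ell_+\}$.
\end{proposition}

\begin{proof}
All constants below are independent of $X$ and $r$.

\emph{Step 1: the thickness grows slowly.} In the situation of
Proposition \ref{sheet}, the function $v_j=\phi^j_+-\phi^j_-$ is positive
and decreasing in time. It solves a linear equation whose coefficients
tend smoothly to those of the heat equation. By Harnack's inequality and
monotonicity in time, $v_j/v_j(0,-1)$ is locally bounded on $\{t<0\}$. By
Lemma \ref{widder}, it tends to $1$.

Put $w(R)=R^{-m}\mathrm{vol}(K_{-R^2}\cap B_R)$. By compactness, there is
$\varepsilon>0$ such that $\delta(0,R)\le\varepsilon$ has two
consequences. First, $w(2R)\le2^{1/20}w(R)$. Second, in $B_{2R}$ the set
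$K_{-R^2}$ is the region between two graphs that have slope at most $1$,
second derivatives at most $1/R$, and difference at most $Cw(R)$. By
Lemma \ref{isol} we can choose $\delta_1$ so that this applies to all
$R\ge1$. Then $w(R)\le CR^{1/20}$ for dyadic $R\ge1$.

\emph{Step 2: a fixed hyperplane.} Take $R=S^2$, with $S$ large and
dyadic, and recall that $0\in K_{-S^4}$. By Taylor's formula there is a
hyperplane $\Pi_S$ through the origin such that $K_{-S^4}\cap B_S$ lies
within $CS^{1/10}$ of $\Pi_S$, and $\Pi_S\cap B_S$ lies within
$CS^{1/10}$ of $K_{-S^4}$. Since $K_{-S^4}\subset K_{-(2S)^4}$, the angle
between $\Pi_S$ and $\Pi_{2S}$ is at most $CS^{-9/10}$. So $\Pi_S$
converges at this rate to a hyperplane, which we take to be $\{z=0\}$.
Choosing $S$ comparable to $1+|x|+|t|$, we get
\begin{equation}\label{height}
|z|\le C(1+|y|+|t|)^{1/10}\qquad\text{on }K_t,\quad t\le0 .
\end{equation}

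\emph{Step 3: the sheets extend beyond the parabolic scale.} Let $\tau$ be
large and $\rho=\tau^{1/4}$. Suppose that $|y|\le2\tau^{2/3}$,
$-\tau\le s\le0$, and that $K_s$ meets $B_{3\rho}((y,0))$. We claim that,
over the disc of radius $\rho$ about $y$, the set $K_{s-\rho^2}$ is the
region between two graphs of slope at most $1$ and height less than
$\rho$. If not, rescale a sequence of counterexamples with
$\tau\to\infty$ by $1/\rho$ about $((y,0),s)$. For $t<0$ the limit sets
$K'_t$ are nonempty, and they lie in $\{z=0\}$ by \eqref{height}. Lemma
\ref{hole} and Proposition \ref{sheet} give a contradiction.

Start from $0\in K_0$ and iterate the claim. As long as $k\rho^2\le\tau$,
the set $K_{-k\rho^2}$ meets $B_\rho((y,0))$ whenever
$|y|\le\min\{2k\rho,2\tau^{2/3}\}$. For $k=\lceil\tau^{5/12}\rceil$ this
covers all $|y|\le2\tau^{2/3}$, and $(k+1)\rho^2\le\tau$. So we may apply
the claim once more, with $s=-\tau+\rho^2$. We conclude that, for
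$t\le-\tau_0$, the part of $K_t$ over $\{|y|\le2|t|^{2/3}\}$ is the region
between two graphs $\phi_-<\phi_+$ of slope at most $1$.

\emph{Step 4: convergence.} Each $\phi=\phi_\pm$ solves
$$
\partial_t\phi-\Delta\phi=-\frac{D^2\phi(D\phi,D\phi)}{1+|D\phi|^2},
$$
and $|\phi|\le C|t|^{1/10}$ by \eqref{height}. Use the interior estimates
of \cite{eh}, and then linear Schauder estimates, at scale $|t|^{1/2}$.
For $|y|\le|t|^{2/3}$ they give $|D\phi|\le C|t|^{-2/5}$ and
$|D^2\phi|\le C|t|^{-9/10}$.

Let $\psi=\chi(y/|t|^{2/3})\phi$, where $\chi\in C_c^\infty(B_1)$ equals
$1$ on $B_{1/2}$. Then $\partial_t\psi-\Delta\psi=f_1+f_2$, where
$|f_1|\le C|t|^{-17/10}$, and $f_2$ is bounded and supported in
$\{|y|\ge\frac12|t|^{2/3}\}$. Duhamel's formula reads
$$
\psi(\cdot,t)=G_{t+S}*\psi(\cdot,-S)
+\int_{-S}^tG_{t-s}*(f_1+f_2)(\cdot,s)\,\di s .
$$
For $|y|\le\frac14|t|^{2/3}$, the integrand is bounded by
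$C|s|^{-17/10}+Ce^{-c|s|^{1/3}}$. So the integral converges as
$S\to\infty$, and it is bounded by $C|t|^{-7/10}$. The first term must
then converge too. Its first derivatives in $y$ and $t$ are
$O(S^{-2/5})$ for $t\ge-S/2$, so its limit is a constant $\ell_\pm$.
\end{proof}

By \eqref{hyp}, Proposition \ref{slab} applies at some scale, so $U$ is a
slab. Normalize it to be $\{|z|<1\}$, and call $\{z=\pm1\}$ the
\emph{walls}. By Lemma \ref{hole} and compactness, $\delta(X,r)\to0$ as
$r\to\infty$, uniformly in $X\in\cM$. Thus Proposition \ref{slab} applies
at one fixed scale to all points. This gives constants $\tau_1,c_1,C$
such that, for every $(y_0,z_0,t_0)\in\cM$ and $\tau\ge\tau_1$, the part
of $M_{t_0-\tau}$ over $\{|y-y_0|\le c_1\tau^{2/3}\}$ consists of two
graphs with
\begin{equation}\label{decay}
|\phi_\pm\mp1|+|D\phi_\pm|+|D^2\phi_\pm|\le C\tau^{-2/5}.
\end{equation}
Any time before $T$ can be moved to $0$. We may therefore assume $T>0$
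and prove that $q=0$ on $\cM_-=\cM\cap\{t\le0\}$. Put $d=1-|z|$.

\begin{lemma}\label{walls}
Let $X_j=(y_j,z_j,t_j)\in\cM_-$, and suppose that $H(X_j)\to0$ or
$d(X_j)\to0$. Then the translates $\cM-(y_j,0,t_j)$ converge smoothly to
the two walls on compact subsets of $\{t\le0\}$. In particular $d$, $|A|$
and $|\nabla z|$ all tend to zero at $X_j$.
\end{lemma}

\begin{proof}
Take any limit flow of these translates; it has $T'\ge T>0$. We first
show that it touches a wall. This is clear if $d(X_j)\to0$. If
$H(X_j)\to0$, apply Lemma \ref{mv} to $g=(1-H/(2H(X_j)))^+$. For every
$\tau>0$ it gives
$$
\int_{M_{t_j-\tau}\cap\{H<2H(X_j)\}}\Phi_{X_j}\ge\frac14 .
$$
Fix $\tau>\tau_1$ so large that the region
$|y-y_j|\ge\frac12c_1\tau^{2/3}$ contributes less than $\frac14$. One of
the two graphs in \eqref{decay} then has a limit $\phi$ with
$\partial_t\phi=0$ at a point $(y_*,-\tau)$, where
$|y_*|\le\frac12c_1\tau^{2/3}$. The function $\partial_t\phi$ has one sign
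and solves a linear parabolic equation. So $\partial_t\phi(y_*,t)=0$ for
all $t\le-\tau$, and \eqref{decay} gives $\phi(y_*,-\tau)=\pm1$.

At any point of contact with a wall, the tangent flows are hyperplanes,
by (L4). Multiplicity two would make the limit a double hyperplane at
earlier times, against \eqref{decay}. So every contact point has density
one. By (L2) and the strong maximum principle, before a time of contact
the whole wall belongs to $\cM'$ and is open in it. By \eqref{decay},
$\cM'$ also has other points at such times. Lemma \ref{split} shows that
the limit consists of two static hyperplanes, and these are the walls by
\eqref{decay}. The convergence is smooth by (L2).
\end{proof}

\begin{lemma}\label{comp}
There are $c,C,d_0>0$ such that $H\ge cd$ on $\cM_-$, and $|A|\le Cd$ on
$\cM_-\cap\{d<d_0\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{walls} there is $c>0$ with $H\ge c$ where $d\ge\frac12$.
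The function $g_1=(cd-H)^+$ is bounded and vanishes near $\{z=0\}$, so
$\Box g_1\le0$ by \eqref{evol}.

By the same lemma there is $d_0\in(0,1)$ such that $|A|\le1$ and
$|\nabla z|^2\le\frac14$ where $d<d_0$. Let $\nu_z$ be the last component
of $\nu$, so that $|\nabla z|^2=1-\nu_z^2$ and
$|\nabla\nu_z|\le|A||\nabla z|$. Where $d<d_0$, \eqref{evol} gives
$$
\Box|A|\le|A|^3\le|A|^2,\qquad
\Box|\nabla z|^2=-2|A|^2\nu_z^2+2|\nabla\nu_z|^2\le-|A|^2 .
$$
Let $g_2=(|A|+|\nabla z|^2-4d/d_0)^+$ on $\{d<d_0\}$, and $g_2=0$
elsewhere. This function is bounded and vanishes for $d\ge d_0/2$, so
$\Box g_2\le0$.

For every $X\in\cM_-$, \eqref{decay} and the area bound give
$\int_{M_s}g_i^2\Phi_X\to0$ as $s\to-\infty$. By Lemma \ref{mv},
$g_1=g_2=0$.
\end{proof}

We can now finish the proof. Let $X_j\in\cM_-$ with $H(X_j)\to0$, and
translate as in Lemma \ref{walls}. By symmetry we may suppose that $X_j$
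lies on the upper sheet. Write this sheet as $z=1-v_j(y,t)$, where
$v_j>0$ and $v_j\to0$ smoothly on compact subsets of
$\R^m\times(-\infty,0]$. By Harnack's inequality, $v_j/v_j(0,0)$ is
locally bounded for $t\le-1$. Lemma \ref{comp} gives
$0<\partial_tv_j\le Cv_j$, so it is locally bounded up to $t=0$. A
subsequence converges, smoothly up to $t=0$, to a nonnegative solution of
the heat equation. This solution is convex by Lemma \ref{widder}. The
second fundamental form of the sheet is $D^2v_j/\sqrt{1+|Dv_j|^2}$, and
so
$$
q(X_j)=o(v_j(0,0)),\qquad\text{while}\qquad H(X_j)\ge c\,v_j(0,0)
$$
by Lemma \ref{comp}. We have shown that
$$
\sup_{\cM_-\cap\{H=2\varepsilon\}}\frac qH\longrightarrow0
\qquad\text{as }\varepsilon\to0 .
$$
Apply Proposition \ref{pinch} at any $X\in\cM_-$, and let first
$r\to\infty$ and then $\varepsilon\to0$. This gives $q(X)=0$ and proves
Theorem \ref{main}. \qed

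\begin{remark}
We justify Remark \ref{transl}. Since $\Omega$ is convex, the sign of the
infinite boundary value of $u$ is locally constant on $\partial\Omega$,
and $\partial\Omega$ is connected unless $\Omega$ is a slab. So $u$
extends to a continuous function $\bar u:\R^m\to[-\infty,+\infty]$ that
is infinite outside $\Omega$. The sets $K_t=\{x_{m+1}\ge\bar u+t\}$ form
a mean convex ancient flow. Their boundaries lie in $\Omega\times\R$,
hence in a fixed half-space. The region $U=\{\bar u<+\infty\}\times\R$ is
$\Omega\times\R$, a half-space or $\R^{m+1}$, so it is convex and Theorem
\ref{main} applies.
\end{remark}

\section{Proof of Theorem \ref{main2}}

An increasing union of convex sets is convex, and $U=\R^{m+1}$ if $M_t$
leaves every compact set as $t\to-\infty$. So let $U$ be convex and
$m\le6$. Fix $X\in\cM$; we must show that $q(X)=0$.

Let $\cM^j$ be rescalings about $X$ that converge to a blow-down, and let
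$\Sigma=M'_{-1}$. By Proposition \ref{shrink} and (L2), $\Sigma$ is a
smooth properly embedded self-shrinker with Euclidean area growth, and
its mean curvature does not change sign on any component. By the theorem
of Huisken \cite{hu} and Colding--Minicozzi \cite[Theorem 0.17]{cm}, each
component is a rotation of $\mathbb S^k(\sqrt{2k})\times\R^{m-k}$ for
some $0\le k\le m$, where $k=0$ stands for a hyperplane. Any two of these
intersect, so $\Sigma$ is connected. If $k=0$, multiplicity one is
excluded as before. Then \eqref{hyp} holds, and Section \ref{sec3} gives
the conclusion.

Let $k\ge1$. The multiplicity is one by Proposition \ref{shrink}(i), so
the convergence is smooth for $t<0$. One could now appeal to \cite{bl},
but Proposition \ref{pinch} gives a direct argument. At time $-2$ the
cylinder has $H\ge\frac12$. Fix $L>1$ and apply Lemma \ref{mv} on $\cM^j$
with $g=(1-4H)^+$ and $s=-2$. At that time $g$ vanishes on any given ball
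for large $j$. Hence $g\to0$ uniformly on
$\cM^j\cap P(0,L)\cap\{t\ge-1\}$, and $H>\frac18$ there for large $j$.
The points of $\cM^j\cap P(0,L)$ with $H=\frac18$ thus have $t\le-1$, and
at those points $q\to0$ by smooth convergence. The ratio $q/H$ is scale
invariant, so Proposition \ref{pinch} with $\varepsilon=\frac1{16}$
yields
$$
\frac qH(X)\le\frac C{L^2}.
$$
Letting $L\to\infty$ completes the proof. \qed

\end{document}
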